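\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\title[The Payne--P\'olya--Weinberger sum conjecture]{The Payne--P\'olya--Weinberger sum conjecture in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every sufficiently large dimension $d$, the ball is shown to maximize the ratio $(\lambda_2+\dots+\lambda_{d+1})/\lambda_1$ of Dirichlet eigenvalues. The bound persists under an arbitrary magnetic field and a non-negative electric potential. For these operators the sharp bound on $\lambda_2/\lambda_1$ is obtained in all dimensions.
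\end{abstract}

\maketitle

\section{Introduction and main results}

Let $0<\lambda_1^0<\lambda_2^0\le\dots$ be the Dirichlet eigenvalues of a domain $\Omega\subset\R^d$, and let $j_\nu$ be the first positive zero of the Bessel function $J_\nu$. For a ball, $\lambda_2^0=\dots=\lambda_{d+1}^0=K_d\lambda_1^0$, where
\[
K_d:=j_{d/2}^2/j_{d/2-1}^2 .
\]
Two conjectures on the low eigenvalues go back to the work of Payne, P\'olya and Weinberger \cite{PPW} on planar domains; see \cite{A} for their history. The first, $\lambda_2^0\le K_d\lambda_1^0$, was proved by Ashbaugh and Benguria \cite{AB1}. The second is the stronger \emph{sum conjecture}
\begin{equation}\label{eq:conj}
\lambda_2^0+\dots+\lambda_{d+1}^0\le dK_d\,\lambda_1^0 .
\end{equation}
It is listed as open in \cite{LTZ,SZ}. The inequality is known with $d+4$ in place of $dK_d$ \cite{AB2}, and there are non-sharp refinements \cite{AB2,CZ,CQ}. The strongest sharp result is due to Li, Tang and Zhang \cite{LTZ}, following work of Wang and Xia \cite{WX}. It says that the ball maximizes the \emph{harmonic} mean of the gaps $\lambda_{i+1}^0/\lambda_1^0-1$, $1\le i\le d$. Conjecture \eqref{eq:conj} concerns their \emph{arithmetic} mean.

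We prove \eqref{eq:conj} for all large $d$, and we do so for the operators studied by Frank, Laptev and Molchanov \cite{FLM}. Thus $\Omega\subset\R^d$, $d\ge2$, is a domain of finite measure, $0\le V\in L_{1,loc}(\Omega)$ and $A\in L_{2,loc}(\Omega,\R^d)$. With $D=-i\nabla$, the operator
\[
H=(D-A)^2+V
\]
is defined through the closure $h$ of its quadratic form on $C_0^\infty(\Omega)$. As in \cite{FLM}, its resolvent is taken to be compact, and $0<\lambda_1\le\lambda_2\le\dots$ are its eigenvalues.

\begin{theorem}\label{main}
There is an absolute constant $d_0$ such that, for $d\ge d_0$ and all $\Omega$, $A$, $V$ as above,
\begin{equation}\label{eq:main}
\lambda_2+\dots+\lambda_{d+1}\le dK_d\,\lambda_1 .
\end{equation}
If equality holds, then the modulus of any ground state of $H$, extended by zero, is a Dirichlet ground state of a ball. In particular, for $A\equiv V\equiv0$ equality forces $\Omega$ to be a ball up to a null set.
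\end{theorem}

We have not computed $d_0$, and our argument does not settle \eqref{eq:conj} for $d<d_0$. Its simplest special case, however, works in every dimension and answers a question raised in \cite{FLM}.

\begin{theorem}\label{second}
For every $d\ge2$ one has $\lambda_2\le K_d\lambda_1$. Equality has the same consequences as in Theorem \ref{main}.
\end{theorem}

Not every conjecture of this type survives a magnetic field. The bound $\lambda^0_{k+1}\le K_d\lambda^0_k$ is expected for all $k$. It is known for $k\le4$ (see \cite{SZ}) and for $d=2$ \cite{HSZZ}. Its magnetic analogue is false.

\begin{proposition}\label{counter}
For $d=3$ and $V\equiv0$, the supremum of $\lambda_{k+1}/\lambda_k$ over $\Omega$, $A$ and $k$ is at least $11/5$, whereas $K_3=2.04\ldots$
\end{proposition}

Let us describe the proof of Theorem \ref{main}. The trial functions of \cite{AB1} are adapted to a ball. When the gaps are unequal, they lose the difference between the arithmetic and the harmonic mean. We adapt them instead to an ellipsoid whose axes are inversely proportional to the gaps. Their profile is taken from a ball of a \emph{real} dimension $n\le d$, determined by the sum of the gaps and the sum of their cubes. The anisotropy then costs $O(d^{-11/6}(d-n))$, while lowering the dimension from $d$ to $n$ gains a multiple of $d^{-5/3}(d-n)$. For large $d$ the gain wins, however small $d-n$ is.

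We write $X\lesssim Y$ if $X\le CY$ with an absolute constant $C$, and $X\asymp Y$ if $X\lesssim Y\lesssim X$. The constants implied by $O(\cdot)$ are absolute too.

\section{Proof of Theorem \ref{main}}

\subsection{Main ingredients}

By scaling we assume $\lambda_1=1$. Fix a normalized ground state $\omega$, extend $u:=|\omega|$ by zero to $\R^d$, and put
\[
\av F:=\int_{\R^d}Fu^2\,dx .
\]
Let $\mathcal V$ be the closure in the form norm of the set of products $\psi\omega$ with $\psi$ real, bounded and Lipschitz. This is a real Hilbert space, compactly embedded in $L_2(\Omega)$. Its elements are real functions times $\omega$, so their $L_2$ scalar products are real. The form $\re h$ on $\mathcal V$ has an orthonormal eigenbasis $w_0=\omega,w_1,w_2,\dots$, with eigenvalues $1+\gamma_i$, where $0=\gamma_0\le\gamma_1\le\dots$. The variational principle for sums of eigenvalues gives
\begin{equation}\label{eq:fan}
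\sum_{i=1}^m(\lambda_{i+1}-1)\le\sum_{i=1}^m\gamma_i,\qquad m\ge1 .
\end{equation}
It therefore suffices to study the $\gamma_i$. For real $n\ge2$ we put
\[
\nu:=\frac n2-1,\qquad R:=j_\nu,\qquad \tau=\tau(n):=\frac{j_{\nu+1}^2}{j_\nu^2}-1,\qquad S(n):=n\tau(n).
\]
We use four propositions, which are proved in the following sections. The first shows that no single gap is large.

\begin{proposition}\label{universal}
One has $\sum_{i=1}^d\gamma_i\le4$ and $(d-4)\gamma_d\le8$.
\end{proposition}

The second quantifies the gain from lowering the dimension.

\begin{proposition}\label{bessel}
For large $n$,
\[
4-S(n)\asymp n^{-2/3},\quad S'(n)\asymp n^{-5/3},\quad R-\frac n2\asymp n^{1/3},\quad \tau R^2-n\asymp n^{1/3}.
\]
\end{proposition}

The third will take care of equal gaps.

\begin{proposition}\label{radial}
For every $d\ge2$ one has $\gamma_1\le\tau(d)$. If equality holds, then $u$ is a Dirichlet ground state of a ball.
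\end{proposition}

The fourth is the heart of the paper. Given a set $I\subset\{1,\dots,d\}$ of $m\geq 1$ indices with $\gamma_i>0$, we define
\begin{equation}\label{eq:n}
\Sigma:=\sum_{i\in I}\gamma_i,\qquad n:=\Sigma^{3/2}\Big(\sum_{i\in I}\gamma_i^3\Big)^{-1/2},\qquad b_i:=\frac{n\gamma_i}\Sigma .
\end{equation}
By H\"older's inequality $n\le m$, with equality only if the $\gamma_i$, $i\in I$, coincide.

\begin{proposition}\label{aniso}
There are absolute constants $n_0$ and $C$ such that, if $n\ge n_0$, $\Sigma\ge3$ and $n^{-7/8}\le b_i\le3$ for all $i\in I$, then
\[
\Sigma\le S(n)+Cn^{-11/6}(m-n).
\]
\end{proposition}

\subsection{Proof of the main results}

Theorem \ref{second} follows from \eqref{eq:fan} and Proposition \ref{radial}. For the statement about $\Omega$ in the equality case, recall that $u>0$ in $\Omega$ when $A\equiv V\equiv0$.

\begin{proof}[Proof of Theorem \ref{main}]
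Let $d$ be large and suppose that $\sum_{i=1}^d\gamma_i\ge S(d)$. By \eqref{eq:fan} it is enough to show that equality holds and that $u$ is a ground state of a ball.

Take $I:=\{i\le d:\gamma_i\ge d^{-11/6}\}$. Then
\[
4\ge\Sigma\ge S(d)-(d-m)d^{-11/6}\ge3 .
\]
By Proposition \ref{universal}, $d\ge n\ge\Sigma/\gamma_d\ge3(d-4)/8$ and
\[
d^{-5/6}\lesssim b_i\le\frac{8d}{3(d-4)},\qquad i\in I.
\]
Hence Proposition \ref{aniso} applies. Together with Proposition \ref{bessel} it yields
\[
d^{-5/3}(d-n)\lesssim S(d)-S(n)\lesssim d^{-11/6}\big((d-m)+(m-n)\big).
\]
For large $d$ this forces $n=m=d$. Therefore $\gamma_1=\dots=\gamma_d\ge\tau(d)$, and Proposition \ref{radial} finishes the proof.
\end{proof}

\section{Universal bounds and the choice of coordinates}

\subsection{The ground state representation}

\begin{lemma}\label{gsr}
Let $\psi$ be a real, possibly unbounded, Lipschitz function on $\R^d$. Then $\psi w_i\in\mathcal V$ and
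\begin{equation}\label{eq:gsr}
h[\psi w_i]=\int\big((1+\gamma_i)\psi^2+|\nabla\psi|^2\big)|w_i|^2\,dx .
\end{equation}
In particular,
\begin{gather}
\int|\nabla(\psi u)|^2\,dx\le\av{\psi^2+|\nabla\psi|^2},\label{eq:local}\\
\gamma_i\av{\psi^2}\le\av{|\nabla\psi|^2}\qquad\text{if }\psi\omega\perp w_0,\dots,w_{i-1}.\label{eq:gap}
\end{gather}
\end{lemma}

\begin{proof}
Multiplication by a bounded $\psi$ preserves $\mathcal V$, and \eqref{eq:gsr} follows from $h[\psi w]=\re h[\psi^2w,w]+\int|\nabla\psi|^2|w|^2dx$. By the diamagnetic inequality and $V\geq 0$, we have $\|\nabla|w|\|^2\le h[w]$. Since $|\Omega|<\infty$, the Faber--Krahn inequality provides $L$ such that $h[w]\ge(2+\gamma_i)\|w\|^2$ whenever $w$ vanishes for $|x|<L$. Taking $\psi=\min\{(|x|-L)_+,N\}$ in \eqref{eq:gsr} and letting $N\to\infty$, we find $|x|w_i\in L_2$. Now \eqref{eq:gsr} extends to unbounded $\psi$ by truncation. Its case $i=0$ gives \eqref{eq:local} and \eqref{eq:gap}.
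\end{proof}

We shall use \eqref{eq:local} as follows. Let $\psi\ge0$ be bounded and Lipschitz, let $\Phi=\psi^2$, and let $X$ be a Lipschitz vector field with $|X|\le\mathrm{const}\cdot\psi$. Expanding the square and using $-2\int uX\cdot\nabla u\,dx=\av{\Div X}$, we get
\begin{equation}\label{eq:square}
\int_{\psi>0}\Big|\nabla(\psi u)-\frac{Xu}\psi\Big|^2dx
\le\int_{\psi>0}\Big(\Phi+\Div X+\frac{|X-\frac12\nabla\Phi|^2}\Phi\Big)u^2\,dx .
\end{equation}
For $X=\psi^2Z$ this implies
\begin{equation}\label{eq:hardy}
0\le\av{|\nabla\psi|^2+\psi^2\big(1+\Div Z+|Z|^2\big)} .
\end{equation}

\subsection{Orthogonality}

The next lemma is a variant of the centering and rotation arguments of \cite{AB2,AB3}.

\begin{lemma}\label{coordinates}
Let $F$ be bounded, continuous and even in each of its $d$ variables, with $\inf(1+|x|)F(x)>0$. Then there are Cartesian coordinates in which
\[
x_iF(x)\,\omega\perp w_0,\dots,w_{i-1},\qquad 1\le i\le d .
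\]
\end{lemma}

\begin{proof}
For an orthonormal frame $(e_1,\dots,e_d)\in O(d)$, a point $y\in\R^d$ and $0\le j<i\le d$, define the real numbers
\[
T_{ij}:=\int e_i\cdot(x-y)\,F\big(e_1\cdot(x-y),\dots,e_d\cdot(x-y)\big)\,\omega\overline{w_j}\,dx .
\]
We need a zero of the continuous map $T$. If $|y|=L$ is large, then
\[
\sum_i(e_i\cdot y)T_{i0}=\av{y\cdot(x-y)F}<0 .
\]
Indeed, the region $|x|\le L$ contributes at most $-cL$ with some $c>0$, and its complement contributes at most $o(L)$.

We compare $T$ with the map $T^0$ for which $T^0_{i0}=-e_i\cdot y$ and $T^0_{ij}$, $j\geq1$, is the $j$-th component of $e_i$. No convex combination of $T$ and $T^0$ vanishes for $|y|=L$. Both maps are equivariant under the free action $e_i\mapsto\pm e_i$ of $\mathbb Z_2^d$. They are therefore sections of a vector bundle over the compact manifold $(O(d)\times\{|y|\le L\})/\mathbb Z_2^d$, whose rank $d(d+1)/2$ equals the dimension of the base. A triangular orthogonal matrix is diagonal, so $T^0$ has exactly one zero on the quotient, and this zero is non-degenerate. By homotopy invariance of the number of zeros modulo two, $T$ has a zero.
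\end{proof}

\subsection{Proof of Proposition \ref{universal}}

Both bounds are classical for the Dirichlet Laplacian \cite{AB2,Y}, and we adapt the proofs in \cite{AB2,HS}. Lemma \ref{coordinates} with $F=1$, \eqref{eq:gap} and the uncertainty principle give $\gamma_i\le\av{x_i^2}^{-1}\le4\|\partial_iu\|^2$. Since $\|\nabla u\|\le1$ by \eqref{eq:local}, the first bound follows.

Next, put $a_{ij}:=\sum_l(x_lw_i,w_j)^2$. We have
\[
(\gamma_j-\gamma_i)(x_lw_i,w_j)=\re\big(h[x_lw_i,w_j]-h[w_i,x_lw_j]\big)=-2\re\big((\partial_l-\mathrm iA_l)w_i,w_j\big).
\]
From \eqref{eq:gsr} with $\psi=x_l$, and from Bessel's inequality, we obtain
\[
\sum_j(\gamma_j-\gamma_i)a_{ij}=d,\qquad\sum_j(\gamma_j-\gamma_i)^2a_{ij}\le4(1+\gamma_i).
\]
With $\delta_i:=\gamma_d-\gamma_i$ it follows that
\[
\sum_{i=0}^{d-1}\big(d\delta_i^2-4(1+\gamma_i)\delta_i\big)\le\sum_{i=0}^{d-1}\sum_{j\geq 0}\delta_i\delta_j(\gamma_j-\gamma_i)a_{ij}\le0,
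\]
because the terms with $j<d$ cancel and the others are non-positive. By Cauchy--Schwarz, $\sum_{i<d}\delta_i\le4(1+\gamma_d)$. The left side is at least $d\gamma_d-4$, which proves the second bound. \qed

\section{Estimates for Bessel functions}

Let $j_{\nu,k}$ be the $k$-th positive zero of $J_\nu$, $\nu\ge0$. We use the product formula $J_\nu(r)=\mathrm{const}\cdot r^\nu\prod_k(1-r^2/j_{\nu,k}^2)$, the expansion $j_\nu=\nu+c_0\nu^{1/3}+O(\nu^{-1/3})$ with $c_0=1.855\ldots$ \cite[(9.5.14)]{AS}, and Watson's formula \cite[\S15.6]{W}
\begin{equation}\label{eq:watson}
\frac d{d\nu}\log j_{\nu,k}=2\int_0^\infty \mathsf K_0(2j_{\nu,k}\sinh t)\,e^{-2\nu t}\,dt ,
\end{equation}
where $\mathsf K_0(s)=\int_0^\infty e^{-s\cosh t}dt$.

\subsection{Proof of Proposition \ref{bessel}}

Put $p=\nu/j_\nu$ and $q=1/(2j_\nu)$. A substitution in \eqref{eq:watson} gives
\[
\phi(\nu):=\nu\frac d{d\nu}\log j_\nu=p\int_0^\infty \mathsf K_0(s)\exp\Big(-p\,\frac{\arsinh(qs)}q\Big)\frac{ds}{\sqrt{1+q^2s^2}} .
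\]
The right side is a smooth function of $(p,q)$ near $(1,0)$. Since $\int_0^\infty \mathsf K_0e^{-s}ds=1$ and $\int_0^\infty s\mathsf K_0e^{-s}ds=\frac13$, its value at that point is $1$ and its $p$-derivative is $\frac23$. Hence $1-\phi\sim\frac23c_0\nu^{-2/3}$. Moreover $p'=p(1-\phi)/\nu$ and $q'=O(\nu^{-2})$, so $\phi'\sim\frac49c_0\nu^{-5/3}$.

With $L:=\log(1+\tau)=2\int_0^1\phi(\nu+s)(\nu+s)^{-1}ds$ we have
\[
S=4\,\frac{e^L-1}L\int_0^1\phi(\nu+s)\,\frac{\nu+1}{\nu+s}\,ds .
\]
Both fractions are $1+O(\nu^{-1})$, with $\nu$-derivatives $O(\nu^{-2})$. Therefore $4-S\sim\frac83c_0\nu^{-2/3}$ and $dS/d\nu\sim\frac{16}9c_0\nu^{-5/3}$. Finally, $R-n/2\sim c_0\nu^{1/3}$ and
\[
\frac{\tau R^2}n-1=\frac S4\Big(\frac{2R}n\Big)^2-1\sim\frac43c_0\nu^{-2/3}.
\]
This proves the proposition. \qed

\subsection{The radial profiles}

Let $n\ge2$ be real. For $0\le r\le R$ put
\[
z(r):=r^{-\nu}J_\nu(r),\qquad g(r):=\mathrm{const}\cdot\frac{J_{\nu+1}(\sqrt{1+\tau}\,r)}{J_\nu(r)},\qquad g(R)=1,
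\]
and let $g=1$ for $r\geq R$. This is the profile of \cite{AB1}. We set $f:=g/r$ and, following \cite{LTZ,SZ}, $\Phi:=1-g^2$. On $(0,R)$ we also need
\begin{gather*}
\zeta:=\frac{z'}z,\qquad a:=\frac{n-1}{2r},\qquad\xi:=\zeta+a,\qquad U:=\frac{(n-1)(n-3)}{4r^2},\\
\alpha:=\frac{\Phi\zeta+\frac12\Phi'}r,\qquad k:=\Phi\xi+\tfrac12\Phi',\qquad W_0:=g'^2+(n-1)f^2-\tau g^2 .
\end{gather*}
Bessel's equation gives
\begin{equation}\label{eq:ode}
\xi'+\xi^2=U-1,\qquad g''+2\xi g'+\Big(\tau-\frac{n-1}{r^2}\Big)g=0 .
\end{equation}
The first equation is equivalent to $\zeta'+\zeta^2+2a\zeta=-1$, and the second to $\frac12\Phi''+\xi\Phi'=-W_0$. Consequently
\begin{align}
W_0+\Phi+n\alpha+r\alpha'+\Phi\zeta^2&=0,\label{eq:id1}\\
W_0+\Phi(1-U)+k'+\Phi\xi^2&=0.\label{eq:id2}
\end{align}
The restriction of $g$ to $[0,R]$ is analytic, and $\xi-(r-R)^{-1}$ is bounded near $R$. So \eqref{eq:ode} shows that $g'(R)=0$ and $3g''(R-)=(n-1)R^{-2}-\tau$.

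As $\mathsf K_0$ is decreasing, \eqref{eq:watson} shows that $j_{\nu,l}/j_\nu$ decreases strictly in $\nu$ for $l\geq2$. That is, $R<\rho_l:=Rj_{\nu+1,l}/j_{\nu+1}<j_{\nu,l}$. Since
\[
f(r)=f(0)\prod_{l\ge2}\frac{1-r^2/\rho_l^2}{1-r^2/j_{\nu,l}^2},
\]
it follows, as in \cite{AB1,HSZZ}, that on $[0,R]$
\[
Q:=\frac{rg'}g=1+\frac{rf'}f=1-\sum_{l\ge1}c_l\Big(\frac rR\Big)^{2l},\qquad c_l>0,\quad\sum_lc_l=1 .
\]
Hence, on $[0,R]$,
\begin{equation}\label{eq:f}
0\le-\frac{f'}f\le\frac r{R^2},\qquad 1\le Rf\le\sqrt e,\qquad 0\le-Q'\le-Q'(R)=\frac{\tau R^2-n+1}{3R}.
\end{equation}
Moreover $\tau R^2>n-1$, and $g'=fQ>0$ on $[0,R)$. Thus $\Phi$ is positive on $[0,R)$ and has a double zero at $R$. It follows that $\sqrt\Phi$ and $\alpha$ are Lipschitz on $[0,R]$, that $k$ is Lipschitz away from $0$, and that $\alpha/\sqrt\Phi$ and $k/\sqrt\Phi$ are bounded near $R$. Note also that $0\le-f'\le f/R$ on all of $[0,\infty)$.

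We measure the distance to $R$ by
\[
\sigma:=R-r,\qquad\ell:=n^{1/3},\qquad\Lambda:=1+\sigma/\ell .
\]

\begin{lemma}\label{profiles}
Let $n$ be large. For $0<r<R$,
\begin{gather}
g'+|\Phi'|\lesssim n^{-5/3}\sigma,\qquad\Phi\lesssim n^{-5/3}\sigma^2\lesssim\Lambda^2\Phi,\label{eq:Phi}\\
r/n\le-\zeta\lesssim1+1/\sigma.\label{eq:zeta}
\end{gather}
For $R/4\le r<R$,
\begin{equation}\label{eq:xi}
|U-1|\lesssim\frac\Lambda{\ell^2},\qquad\Big|\tau-\frac{n-1}{r^2}\Big|\lesssim n^{-5/3}\Lambda,\qquad|\xi|\lesssim\frac{\Lambda^2}\sigma .
\end{equation}
For $r\le R/2$ one has $|\alpha|+|\alpha'|\lesssim1$ and $|\Phi'|\lesssim r$.
\end{lemma}

\begin{proof}
By \eqref{eq:f} and Proposition \ref{bessel}, $Q\lesssim n^{-2/3}\sigma$. This gives the upper bounds on $g'$, $|\Phi'|$ and $\Phi$.

For the lower bound on $\Phi$, let $\sigma\le c\ell$ with a small absolute $c$. On $[r,R]$ we then have $U<1$, $g\ge\frac12$ and $\tau-(n-1)s^{-2}\gtrsim n^{-5/3}$. The function $y:=r^{(n-1)/2}z$ solves $y''=(U-1)y$, so it is concave there and $y(s)\ge y(r)(R-s)/\sigma$. By \eqref{eq:ode},
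\[
g'(r)=y(r)^{-2}\int_r^Ry^2g\Big(\tau-\frac{n-1}{s^2}\Big)ds\gtrsim n^{-5/3}\sigma .
\]
Since $\Phi$ is monotone, we get $\Phi\gtrsim n^{-5/3}\min\{\sigma,\ell\}^2$ on $(0,R)$. This proves \eqref{eq:Phi}.

The first two bounds in \eqref{eq:xi} follow from Proposition \ref{bessel}, even for $r\ge R/8$. So if $r\ge R/4$, then $\xi'\le N^2-\xi^2$ within distance $\sigma/6$ of $r$, with a constant $N\lesssim\Lambda(r)^{1/2}/\ell\lesssim1$. Hence $|\xi(r)|\le N+6/\sigma$, since otherwise $\xi$ would blow up in that interval. This gives the last bound in \eqref{eq:xi}, and also the upper bound in \eqref{eq:zeta} for $r\ge R/4$.

Finally, $Y:=-\zeta/r=\sum_l2(j_{\nu,l}^2-r^2)^{-1}$ satisfies $Y(0)=1/n$ and $0\le Y'\le rY^2$. This completes \eqref{eq:zeta} and shows that $Y\lesssim1/n$ for $r\le R/2$. The last assertion follows from $\alpha=-\Phi Y-f^2Q$ and $\Phi'=-2rf^2Q$.
\end{proof}

\section{Upper bounds on the gaps}

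\subsection{Proof of Proposition \ref{radial}}

The computation in this case is the energy identity of Song and Zhang \cite[Proposition 3.2]{SZ}, which extends an estimate from \cite{LTZ}. Take $n=d$ and $r=|x|$, and choose coordinates by Lemma \ref{coordinates} with $F=f(r)$. Summing \eqref{eq:gap} over the functions $x_if$ gives $(\gamma_1-\tau)\av{g^2}\le\av{W_0}$, where $W_0=(d-1)r^{-2}-\tau<0$ for $r>R$. We add \eqref{eq:square} with $X=\alpha x\one_{r<R}$ and use \eqref{eq:id1}. The result is
\[
(\gamma_1-\tau)\av{g^2}+\int_{r<R}\Phi z^2\Big|\nabla\frac uz\Big|^2dx+\int_{r>R}|W_0|u^2\,dx\le0 .
\]
Hence $\gamma_1\le\tau$. In case of equality, $u$ vanishes for $r>R$ and is a multiple of $z$ for $r<R$. \qed

\subsection{Anisotropic trial functions}

For the rest of this section we assume the hypotheses of Proposition \ref{aniso}, and the profiles are those of the dimension $n$ in \eqref{eq:n}. All the auxiliary functions depend only on the variables $x_i$, $i\in I$. In formulas $x$ denotes this part of the coordinate vector.

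Let $B:=\operatorname{diag}(b_i)_{i\in I}$. The definition of $n$ is made so that
\[
\tr B=\tr B^3=n .
\]
Put $\kappa:=n^{-1}\tr B^2$ and $\eta:=(m-n)/n$. We have $\sum(b_i-1)^2(b_i+2)=2n\eta$, $\sum b_i(b_i-1)^2=2n(1-\kappa)$ and $b_i\le3$. Therefore
\begin{equation}\label{eq:eta}
\sum_{i\in I}(b_i-1)^2\le n\eta,\qquad0\le1-\kappa\le\eta,\qquad\kappa\ge\tfrac13 .
\end{equation}
From now on the profiles, as well as $\sigma$ and $\Lambda$, are evaluated at $r:=|Bx|$. We write
\begin{gather*}
\theta:=Bx/r,\qquad s_j:=\theta\cdot B^j\theta,\qquad s:=s_1,\qquad t:=s-\kappa,\\
e:=B\theta-s\theta,\qquad P:=|(B-1)\theta|^2 .
\end{gather*}
Then $e\perp\theta$ and $|e|^2=s_2-s^2$. Differentiation gives
\begin{equation}\label{eq:calc}
\begin{gathered}
\nabla r=B\theta=s\theta+e,\qquad\nabla s_j=\frac2rB(B^j-s_j)\theta,\\
\Div\theta=\frac{n-s}r,\qquad\Delta r=\frac{n\kappa-s_2}r,\qquad\Div e=-\frac{nt+3|e|^2}r .
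\end{gathered}
\end{equation}
We also fix a smooth function $0\le\chi(r)\le1$ with $\chi=0$ for $r\le R/4$, $\chi=1$ for $r\ge R/2$ and $|\chi'|\lesssim1/n$.

Choose coordinates by Lemma \ref{coordinates} with $F=f(r)$. By \eqref{eq:gap}, for $i\in I$,
\begin{equation}\label{eq:trial}
\gamma_i\av{x_i^2f^2}\le\av{f^2+2rff'\theta_i^2+s_2f'^2x_i^2}.
\end{equation}
Here $f'\le0$, and $s_2f'^2\le9f^2/R^2\le\frac12\gamma_if^2$ because $\gamma_i\ge3n^{-15/8}$. Therefore
\begin{equation}\label{eq:moment}
b_i\av{x_i^2f^2}\le n\av{f^2}.
\end{equation}
Now multiply \eqref{eq:trial} by $b_i$, sum over $i\in I$, and insert
\[
\sum b_ix_i^2=(2-s)r^2+\sum(b_i-1)^2b_ix_i^2 .
\]
The contribution of the last sum is controlled by \eqref{eq:eta} and \eqref{eq:moment}. We arrive at
\begin{equation}\label{eq:start}
\frac{\Sigma-S(n)}n\av{g^2}\le\av W+C\eta\av{f^2},
\end{equation}
where
\begin{equation}\label{eq:W}
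W:=W_0+2rff'(s-1)+r^2f'^2\big((2-s)s_2-1\big).
\end{equation}
For $r>R$ we have $W\le(n+C)r^{-2}-\tau<0$ by Proposition \ref{bessel}. For $r<R$ we shall use \eqref{eq:square}, and we put
\[
\mathcal J(X):=W+\Phi+\Div X+\Phi^{-1}\big|X-\tfrac12\nabla\Phi\big|^2 .
\]

\begin{lemma}\label{field}
There are an absolute constant $N\geq1$ and a Lipschitz field $X$ on $\{r\le R\}$, with $|X|/\sqrt\Phi$ bounded, such that almost everywhere
\[
\mathcal J(X)\lesssim n^{-5/3}\frac{\Lambda^{2N}}{1+\sigma}(P+\eta).
\]
\end{lemma}

Near $r=R$ this error is too large to be treated pointwise. The next lemma, an estimate of Agmon type \cite{Ag}, shows that $u$ has little mass both there and in the region where $\Lambda$ is large.

\begin{lemma}\label{layer}
Let $N\geq1$, and let $M\ge0$ be a Lipschitz function of $(x_i)_{i\in I}$ with $|\nabla M|\lesssim n^{-1/2}M$. Then
\[
\av{M^2\Lambda^{2N}(1+\sigma)^{-1/2}\one_{r<R}}\le C_N\,n^{-1/6}\av{M^2\one_{r<2R}}.
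\]
\end{lemma}

We prove these lemmas in the next two subsections.

\begin{proof}[Proof of Proposition \ref{aniso}]
Take $M^2:=\eta+R^{-2}|(B-1)Bx|^2$. By \eqref{eq:eta}, $|\nabla M|\lesssim(\eta/n)^{1/2}\le n^{-1/2}M$. For $r\ge R/2$ we have $P\le4M^2$, and for $r\le R/2$ we have $P\le n\eta\lesssim\Lambda^2M^2$. Since $f\asymp1/n$ for $r<2R$, \eqref{eq:eta} and \eqref{eq:moment} give $\av{M^2\one_{r<2R}}\lesssim\eta n^2\av{f^2}$. Thus \eqref{eq:square} and the two lemmas yield
\[
\av W\le\av{\mathcal J(X)\one_{r<R}}\lesssim n^{-11/6}\eta\,n^2\av{f^2}.
\]
Lemma \ref{layer} with $M=N=1$ shows that $\av{f^2\one_{r<R/2}}\lesssim n^{-1/6}\av{f^2}$. As $g=rf$, this implies $n^2\av{f^2}\lesssim\av{g^2}$ for large $n$. Now \eqref{eq:start} gives $\Sigma-S(n)\lesssim n^{-11/6}\,n\eta$, which is the assertion.
\end{proof}

\subsection{Proof of Lemma \ref{layer}}

We apply \eqref{eq:hardy} with $\psi=M\Lambda_+^N$ and $Z=Z_1+Z_2$, where
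\[
Z_1:=(\Xi-1)\frac{Bx}R,\qquad\Xi:=\frac14\Big(\frac{1+\sigma_+}R\Big)^{1/2},\qquad Z_2:=\frac{\chi te}{18}.
\]
The function $\psi$ is supported in $\{r\le R+\ell\}$, and on this set $|\nabla\psi|^2\le C_N\ell^{-2}(\psi^2+M^2)$. The fields $Z_1$ and $Z_2$ are orthogonal. Using $n/R=2+O(\ell^{-2})$, we compute
\[
1+\Div Z_1+|Z_1|^2=\Xi^2+(1-\Xi)^2\Big(\frac{r^2}{R^2}-1\Big)-\frac{rs\,\one_{r<R}}{8R\sqrt{R(1+\sigma)}}+O(\ell^{-2}).
\]
Since $(1-\Xi)^2\ge\frac12$, the first two terms on the right add up to at most $-\sigma_+/(4R)+O(\ell^{-2})$. By \eqref{eq:calc}, $n/r\ge1$ and $|e|^2\le9$, we also have
\[
\Div Z_2+|Z_2|^2\le-\chi t^2/36+O(1/n).
\]
Now $s+t^2\gtrsim1$, because $s\geq0$ and $s-t=\kappa\ge\frac13$. Moreover $\sigma/R\ge\frac12$ for $r\le R/2$. Hence, with an absolute $c>0$,
\[
1+\Div Z+|Z|^2\le C\ell^{-2}-c\Big(\frac\sigma n+\frac1{\sqrt{n(1+\sigma)}}\Big)\one_{r<R}.
\]
In \eqref{eq:hardy}, the term $c\psi^2\sigma/n$ absorbs the terms of order $\ell^{-2}$ except where $\sigma\le C_N\ell$. In that region $\psi\le C_NM$. Therefore
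\[
n^{-1/2}\av{\psi^2(1+\sigma)^{-1/2}\one_{r<R}}\le C_N\ell^{-2}\av{M^2\one_{r<2R}},
\]
as claimed. \qed

\subsection{Proof of Lemma \ref{field}}

We work on $\{0<r<R\}$ and write $F\preceq G$ if $|F|\le C\Lambda^CG$ with an absolute $C$. Put
\[
\epsilon:=\frac{n^{-5/3}}{1+\sigma}.
\]
Since $1+\sigma\le\ell\Lambda$, we have $n^{-2}\preceq\epsilon$. For $r\le R/2$ we have $\Lambda\gtrsim n^{2/3}$, so there any quantity bounded by a fixed power of $n$ is $\preceq\epsilon/n$. We also set
\[
\mu:=\kappa^2+|e|^2\asymp1,\qquad v:=\frac{\kappa\theta+e}\mu .
\]

By a \emph{null expression} we mean a fixed rational function $G$ of $s_1,\dots,s_4,\kappa$ whose denominator is a power of $\mu=\kappa^2+s_2-s_1^2$, and which vanishes when all five variables equal $1$. Any null expression satisfies
\begin{equation}\label{eq:null}
G=c_G(s_2-1)+O(P+\eta)
\end{equation}
with a constant $c_G$. This follows from Taylor's formula on the convex set $\{s_2\ge s_1^2,\ \kappa\ge\frac13\}$, because $s_j-1=\frac j2(s_2-1)+O(P)$, $(s_j-1)^2\lesssim P$ and $0\leq1-\kappa\le\eta$.

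\medskip\noindent\emph{Step 1: reduction to a multiple of $s_2-1$.} Define
\[
X_0:=\alpha Bx+\chi\big(k(B-1)\theta+a\Phi tv\big),\qquad p_0:=\tau-\frac{n-1}{r^2}+\Phi(U-1).
\]
We claim that there is a function $p(r)$ with $(p-\chi p_0)/r\preceq\epsilon/n$ such that
\begin{equation}\label{eq:step1}
\mathcal J(X_0)\le p\,(s_2-1)-c\,\Phi t^2+C\Lambda^C\epsilon(P+\eta),
\end{equation}
where $c>0$ is absolute.

First let $r\le R/2$. By \eqref{eq:id1},
\[
\mathcal J(\alpha Bx)=(W-W_0)+(r\alpha'-\Phi'\zeta)(s-1)+\frac{\Phi'^2}{4\Phi}P .
\]
By \eqref{eq:W} and Lemma \ref{profiles}, this is a finite sum of null expressions multiplied by functions of $r$ of size $O(rn^C)$. The same is true of $\mathcal J(X_0)-\mathcal J(\alpha Bx)$, which vanishes for $r\le R/4$; here we use \eqref{eq:calc}, and \eqref{eq:id2} to bound $k'$. Since $t^2\lesssim P+\eta$, the claim follows from \eqref{eq:null} in this region.

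Now let $r\ge R/2$, so that $a\asymp1$. Since $k=r\alpha+a\Phi$, we have
\[
X_0=\Phi Z+k\nabla r,\qquad Z:=-a\theta+atv .
\]
Thus $X_0-\frac12\nabla\Phi=\Phi(Z+\xi\nabla r)$, and
\begin{equation}\label{eq:J0}
\mathcal J(X_0)=W+\Phi\big(1+\Div Z+|Z|^2\big)+k\big(\Delta r+2Z\cdot\nabla r\big)+s_2\big(k'+\Phi\xi^2\big).
\end{equation}
From \eqref{eq:calc}, $a'=-a/r$ and $n/r=2a+1/r$ we find
\begin{gather*}
\Div(a\theta)=\frac{a(n-2s)}r,\qquad\Div(atv)=\frac{2a^2t(\kappa-t)}\mu+\frac arG_1,\\
|Z|^2=a^2-\frac{2a^2\kappa t}\mu+\frac{a^2t^2}\mu,\qquad v\cdot\nabla r=1+\frac{\kappa t}\mu .
\end{gather*}
Here $G_1$ is a null expression: it consists of $rv\cdot\nabla s=2(\kappa|e|^2+e\cdot Be)/\mu$ and of terms with a factor $t$. Hence, with $G_2:=G_1+2(s-1)$,
\begin{align*}
1+\Div Z+|Z|^2&=1-U-\frac{a^2t^2}\mu+\frac arG_2,\\
\Delta r+2Z\cdot\nabla r&=\frac{\kappa-s_2}r+\frac{2a\kappa t^2}\mu .
\end{align*}
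This explains the term $atv$ in $Z$. It removes a term $-2at$ from the second line and produces a negative square in the first. Subtracting \eqref{eq:id2} from \eqref{eq:J0}, we obtain
\begin{equation}\label{eq:J1}
\begin{split}
\mathcal J(X_0)={}&(k'+\Phi\xi^2)(s_2-1)+\frac{2a\kappa k-a^2\Phi}\mu\,t^2\\
&+(W-W_0)+\frac{a\Phi}rG_2+\frac kr(\kappa-s_2).
\end{split}
\end{equation}

By Lemma \ref{profiles}, $\Phi\preceq1/n$ and $k\preceq n^{-5/3}\sigma$. Together with \eqref{eq:f} and \eqref{eq:W}, this shows that the second line of \eqref{eq:J1} consists of null expressions multiplied by functions of $r$ which are $\preceq n^{-2}\preceq\epsilon$. To these we apply \eqref{eq:null}. Next, by \eqref{eq:id2},
\[
k'+\Phi\xi^2-p_0=-g'^2-\Phi\Big(\tau-\frac{n-1}{r^2}\Big)\preceq n^{-2}.
\]
Finally, $2a\kappa k-\frac12a^2\Phi$ is positive only where $|k|\gtrsim\Phi$. So by \eqref{eq:Phi},
\[
\big(2a\kappa k-\tfrac12a^2\Phi\big)_+\lesssim\min\Big\{|k|,\frac{|k|^3}{\Phi^2}\Big\}\preceq n^{-5/3}\min\{\sigma,\sigma^{-1}\}\preceq\epsilon .
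\]
This proves \eqref{eq:step1}.

\medskip\noindent\emph{Step 2: an ordinary differential equation.} We construct a Lipschitz function $\beta$ on $[0,R]$ with
\begin{equation}\label{eq:beta}
r(\beta'+2\zeta\beta)=-p,\qquad n\beta\preceq\sigma\epsilon,\qquad n\beta'\preceq\epsilon .
\end{equation}
For $r\ge R/4$, Lemma \ref{profiles} gives $p_0\preceq n^{-5/3}$ and $p_0'\preceq n^{-2}$. Hence
\[
\beta_0:=\frac{\chi p_0}{n-1}\cdot\frac\sigma{1+\sigma}
\]
satisfies the two bounds in \eqref{eq:beta}. Since $2r\zeta=2r\xi-(n-1)$, we get from \eqref{eq:xi}
\[
2r\zeta\beta_0+\chi p_0=2r\xi\beta_0+\frac{\chi p_0}{1+\sigma}\preceq\epsilon .
\]
Therefore $p_1:=p/r+\beta_0'+2\zeta\beta_0\preceq\epsilon/n$. We put $\beta:=\beta_0+\beta_1$, where
\[
\beta_1(r):=z(r)^{-2}\int_r^Rz(\rho)^2p_1(\rho)\,d\rho .
\]
Then the equation in \eqref{eq:beta} holds. For $R/2\le r\le\rho<R$, \eqref{eq:zeta} gives $z(\rho)^2\le z(r)^2\exp(-(\rho-r)/2)$. Moreover $\epsilon(\rho)\le(1+\rho-r)\epsilon(r)$ and $\Lambda(\rho)\le\Lambda(r)$. It follows that
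\[
n\beta_1\preceq\min\{\sigma,1\}\,\epsilon .
\]
The same bound holds for $r\le R/2$, since $z$ is decreasing and so $\beta_1$ is bounded by a power of $n$. Finally, $n\beta_1'=-np_1-2n\zeta\beta_1\preceq\epsilon$ by \eqref{eq:zeta}. This proves \eqref{eq:beta}.

\medskip\noindent\emph{Step 3: removal of the term $p\,(s_2-1)$.} Let
\[
X:=X_0+X_1,\qquad X_1:=\beta(r)(B^2-1)Bx .
\]
This field is Lipschitz and $|X|/\sqrt\Phi$ is bounded. By \eqref{eq:beta}, $X_1\preceq\sigma\epsilon\sqrt P$. We have $X_0-\frac12\nabla\Phi=\Phi(\zeta\theta+E)$, where
\[
E:=\frac{\chi k-\frac12\Phi'}\Phi(B-1)\theta+\chi atv\preceq\frac{\sqrt P}\sigma+|t| .
\]
Hence
\[
\mathcal J(X)-\mathcal J(X_0)=\Div X_1+2\zeta\,\theta\cdot X_1+2E\cdot X_1+|X_1|^2/\Phi .
\]
Because $\tr(B^3-B)=0$, we have $\Div X_1=r\beta'\,\theta\cdot B(B^2-1)\theta$. It follows that
\[
\Div X_1+2\zeta\,\theta\cdot X_1=-p\,(s_2-1)+r\beta'\,\theta\cdot(B-1)^2(B+1)\theta ,
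\]
and the last term is $\preceq\epsilon P$. By \eqref{eq:Phi}, $|X_1|^2/\Phi\preceq n^{5/3}\epsilon^2P\le\epsilon P$. Finally, with the constant $c$ from \eqref{eq:step1},
\[
2|E\cdot X_1|\le c\,\Phi t^2+C\Lambda^C\big(\epsilon P+|X_1|^2/\Phi\big).
\]
Adding these estimates to \eqref{eq:step1}, we conclude that $\mathcal J(X)\le C\Lambda^C\epsilon(P+\eta)$. This proves Lemma \ref{field}, and with it Theorem \ref{main}. \qed

\section{Ratios of higher eigenvalues in a magnetic field}

It remains to prove Proposition \ref{counter}. Given a positive integer $q$, define $\delta>0$ by $\pi^2/\delta^2=2q/3$. Let $\Omega$ be the shell $\{1<|x|<1+\delta\}\subset\R^3$ with the negative $x_3$-axis removed. In spherical coordinates, let $A=q(1-\cos\vartheta)\,d\varphi$. This is the potential of a Dirac monopole, and it is smooth in $\Omega$.

The removed segment has capacity zero, so the angular part of $H$ is the monopole Laplacian on the sphere. Its eigenvalues are $l(l+1)-q^2$, $l=q,q+1,\dots$, with multiplicities $2l+1$ \cite{WY}. Thus $H$ is unitarily equivalent to the direct sum, with these multiplicities, of the Dirichlet operators
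\[
-\frac{d^2}{dr^2}+\frac{l(l+1)-q^2}{r^2}\qquad\text{in }L_2(1,1+\delta).
\]
Comparison with constant potentials gives
\[
\lambda_{2q+1}\le\frac{2q}3+q,\qquad\lambda_{2q+2}\ge\min\Big\{\frac{8q}3+\frac q{(1+\delta)^2},\ \frac{2q}3+\frac{3q}{(1+\delta)^2}\Big\}.
\]
As $q\to\infty$ we have $\delta\to0$, and therefore $\liminf\lambda_{2q+2}/\lambda_{2q+1}\ge11/5$. \qed

\end{document}
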